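# Shelah's categoricity conjecture for classes with amalgamation, in ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak K$ be an abstract elementary class with amalgamation and arbitrarily large models, categorical in some $\lambda\ge \mathrm{LS}(\mathfrak K)^{+\omega}$. We prove in ZFC that $\mathfrak K$ is tame and that its categoricity cardinals form an end segment beginning below $\beth_{(2^{\mathrm{LS}(\mathfrak K)})^+}$. The bound $\mathrm{LS}(\mathfrak K)^{+\omega}$ is optimal.

## Annotated Content

§0 **Introduction**
[Earlier work, the theorem, and the results we quote.]

I§1 **The Framework**
[We isolate the property of Ehrenfeucht–Mostowski models that categoricity provides.]

I§2 **Lifting Automorphisms**
[A diagonal argument replaces the weak diamond and gives a symmetric independence relation.]

I§3 **Uniqueness of Independent Amalgams**
[An automorphism of one side of a square is lifted as a limit of products of commutators.]

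I§4 **Forking and Rank**
[We compare different cardinals and treat unions of chains.]

I§5 **Domination and Finite Character**
[Independence of models is detected by finite tuples.]

II§6 **Going Up**
[The class of spans satisfies the same hypotheses, so we can induct on the cardinal.]

II§7 **Categoricity**
[We prove the theorem.]

## §0 Introduction

For an abstract elementary class (AEC) $\mathfrak K$, put $\kappa=\mathrm{LS}(\mathfrak K)$, $h(\kappa)=\beth_{(2^\kappa)^+}$, and
$$\mathrm{Cat}(\mathfrak K)=\{\lambda\ge\kappa:\mathfrak K\text{ is categorical in }\lambda\}.$$
Shelah's categoricity conjecture says that if $\mathrm{Cat}(\mathfrak K)$ contains one cardinal $\ge h(\kappa)$, then it contains them all.

Assuming amalgamation, Shelah [Sh:394] transferred categoricity from a successor $\lambda$ down to the interval $[h(h(\kappa)),\lambda]$. Three questions remained: whether one can go up, whether $\lambda$ may be a limit, and whether $h(h(\kappa))$ can be lowered to $h(\kappa)$ (see [Ba, Appendix D]).

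For $\kappa$-tame classes and successor $\lambda$, Grossberg and VanDieren [GrVD] went up and Vasey [Va1] lowered the bound. Assuming $2^\theta<2^{\theta^+}$ for all $\theta$, Shelah and Vasey [ShVa] settled the first two questions without tameness. Under the same assumption, Vasey [Va3] settled the third and classified the possible spectra.

In ZFC, the recent preprint [OA1] proves eventual categoricity for all AECs, with no bound on the threshold. Its companion [OA2] shows that, under CH, the conjecture with threshold $h(\kappa)$ fails for a class without amalgamation.

We answer all three questions in ZFC.

**0.1 Theorem.** Let $\mathfrak K$ be an AEC with amalgamation and arbitrarily large models. Suppose it is categorical in some $\lambda\ge\kappa^{+\omega}$, or in $\kappa^{+n}$ for infinitely many $n$. Then $\mathrm{Cat}(\mathfrak K)=[\chi,\infty)$ for some $\chi<h(\kappa)$, and $\mathfrak K$ is $\chi$-tame.

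The Hart–Shelah examples [HaSh:323], [BaKo] show that no $\kappa^{+n}$ can replace $\kappa^{+\omega}$. By [OA2], amalgamation cannot be dropped. That categoricity implies tameness here was conjectured in [GrVD, 1.5]. We do not address the remaining part of the classification in [Va3], that a finite spectrum is an interval.

Types are Galois types. We quote the following.

**0.2 Facts.** In (3)–(5), assume amalgamation, joint embedding and arbitrarily large models.

1. [Sh:394, §0] If $\mathfrak K$ has arbitrarily large models, it has an Ehrenfeucht–Mostowski blueprint $\Phi$ of size $\kappa$, with $EM_\tau(I,\Phi)\le_{\mathfrak K}EM_\tau(J,\Phi)$ for $I\subseteq J$.
2. [Sh:394, §0] Otherwise, the sizes of its models have a bound below $h(\kappa)$.
3. [Sh:394, §2] Suppose $\langle M_i:i\le\nu\rangle$ is increasing continuous in $\mathfrak K_\nu$ and each $M_{i+1}$ realizes all types over $M_i$. Then $M_\nu$ is universal over $M_0$. For $\nu>\kappa$, $\nu$-saturated models are $\nu$-model-homogeneous.
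4. [Va2] The model in a categoricity cardinal $\lambda>\kappa$ is saturated.
5. [Sh:394, Lemma 8.7] Let $M_0\le_{\mathfrak K}M$ with $\|M\|\ge\beth_{(2^\kappa)^+}(\|M_0\|)$, and let $p$ be a type over $M_0$. Suppose each element of $M$ fails to realize some restriction of $p$ to a model of size $\kappa$. Then every cardinal above $\kappa$ carries a model that is not $\kappa^+$-saturated.
6. [OA1] An AEC categorical in unboundedly many cardinals is categorical in all sufficiently large cardinals.

Fact 0.2(6) is the only input from a preprint. It is used once, to obtain a successor categoricity cardinal when none is given. For successor $\lambda$, the case of [Sh:394], the proof does not depend on it. For limit $\lambda$, we obtain categoricity in $h(\kappa)$ and in a proper class of cardinals without it.

The main new step is the ZFC proof of uniqueness in §§2–3. Its use of commutators is adapted from the proof of excellence for quasiminimal classes in [BHHKK]. Section 5 adapts the theory of primes and orthogonality in [Sh:h, Ch. III], and the chain argument of [MaSh:285, 4.22] (see also [Va1, §3]). Trading dimension for cardinality goes back to [Sh:87b]. Treating diagrams of models as a new class is central to [ShVa] and [OA1].

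# PART I

## §1 The Framework

We write $\le$ for $\le_{\mathfrak K}$, and "embedding" for $\le_{\mathfrak K}$-embedding. For linear orders, $I\times J$ is the sum of $J$ copies of $I$.

**1.1 Definition.** Let $\mathrm{LS}(\mathfrak K)\le\mu$. Let $E$ be an inclusion-preserving functor from linear orders to $\mathfrak K$ with
$$E(I)=\bigcup\{E(J):J\subseteq I\text{ finite}\},\qquad |I|\le\|E(I)\|\le|I|+\mu .$$

1. A model is *standard* if it is isomorphic to some $E(I)$ with $|I|\ge\mu$.
2. $(U)_\nu$ says: if $I\subseteq J$ and $|I|=|J\setminus I|=\nu$, then every standard extension of $E(I)$ of size $\nu$ embeds in $E(J)$ over $E(I)$.
3. $(\mathfrak K,E)$ is *$\mu$-good* if:
   - (a) $(U)_\nu$ holds for all $\nu\in[\mu,\mu^{+\omega})$;
   - (b) whenever $M$ has size $\mu$ and is the union of a chain of standard models, any two standard extensions of $M$ of size $\mu$ embed over $M$ in a third.

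**1.2 Claim.** Suppose $\mathfrak K$ is as in 0.1 and has joint embedding. Put $E(I)=EM_\tau(\mathbb Q\times I,\Phi)$. Then $(\mathfrak K,E)$ is $\kappa$-good.

*Proof.* Let $I\subseteq J$ be as in $(U)_\nu$, with $\nu$ below a categoricity cardinal $\lambda$. Let $t\in J\setminus I$. In $\mathbb Q\times(I\cup\{t\})$, enlarge the $t$-th copy of $\mathbb Q$ to size $\lambda$. By 0.2(4), the resulting model realizes every type over $E(I)$.

A realization uses finitely many points of the enlarged copy, and these can be moved back into $\mathbb Q$. So $E(I\cup\{t\})$ realizes every type over $E(I)$. Add the points of $J\setminus I$ one at a time and apply 0.2(3). This shows that $E(J)$ is universal over $E(I)$. Clause (b) follows by amalgamation. $\square_{1.2}$

**1.3 Definition.** $N$ is *limit over* $M$, written $M<_*N$, if $(N,M)\cong(E(J),E(I))$ with $\mu\le|I|\le|J\setminus I|$. An increasing continuous chain is *fast* if its non-limit terms are standard and each $M_{i+1}$ contains a limit extension of $M_i$.

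**1.4 Claim.** Assume $(U)_\nu$ for $\mu\le\nu<\theta$. Consider standard models, with $M,M'$ of size $<\theta$ and $N,N'$ of size $\le\theta$.

1. If $M<_*N$, $M'<_*N'$ and $\|N\|=\|N'\|$, then every isomorphism $M\to M'$ extends to an isomorphism $N\to N'$.
2. If $M\le M'<_*N$, or if $M\le N$ and $\|M\|<\|N\|$, then $M<_*N$.
3. Standard models of the same size $\le\theta$ are isomorphic.
4. The union of a fast chain of models of size $<\theta$ is standard.

*Proof.* When all sizes are equal, divide $J\setminus I$ into $\omega$ pieces of full size. A back-and-forth argument using $(U)$ gives (1). It also gives (2), since $(U)$ lets us amalgamate standard extensions of $M$. For larger $N$, iterate along a continuous chain.

For (3), write both models as limit extensions. By $(U)$, and because $E(I),E(J)\le E(I+J)$, the bases can be chosen isomorphic. Apply (1).

For (4), choose $M_i<_*M_i'\le M_{i+1}$. Then $M'_i<_*M'_{i+1}$. By (1), a continuous chain with limit steps is isomorphic to a chain $\langle E(I_i)\rangle$. $\square_{1.4}$

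**1.5 Convention.** For the rest of Part I, $(\mathfrak K,E)$ is $\mu$-good and $\mathfrak C=E(\mu^{+\omega})$. A *model* is a standard submodel of $\mathfrak C$ of size $<\mu^{+\omega}$. By 1.4, isomorphisms between models extend to automorphisms of $\mathfrak C$. We place each $E(J)$ that we use inside $\mathfrak C$, over the part already placed.

A map is *elementary (over $B$)* if it extends to an automorphism of $\mathfrak C$ (fixing $B$ pointwise). We write $a\equiv_Ba'$, and call the tuples *conjugate over $B$*, if $a\mapsto a'$ is elementary over $B$.

Let $\nu\in[\mu,\mu^{+\omega})$ be arbitrary. Sets and tuples of size $\le\nu$, and models of size $\nu$, are *small*. Models of size $\nu^+$ are *large*. A *filtration* of a large model is a continuous chain of small models with limit steps whose union is that model. Any two filtrations agree on a club. By 1.4, an elementary map between small subsets of a large model extends to an automorphism of that model.

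Orders like the following are also used in [Sh:394, §6].

**1.6 Claim.** There is a linear order $\eta$ of size $\nu$ such that $\eta\times\alpha\cong\eta$ whenever $\alpha<\nu^+$ is a successor or has cofinality $\omega$.

*Proof.* Let $\zeta$ be the set of eventually zero sequences in ${}^\omega\nu$, ordered lexicographically. Then $\zeta\times\nu\cong\zeta$, so $\zeta\times(\alpha+1)\cong\zeta$ for $\alpha\le\nu$. A limit $\alpha<\nu^+$ is a sum of $\mathrm{cf}(\alpha)$ smaller successor ordinals. By induction, $\zeta\times\alpha\cong\zeta\times\mathrm{cf}(\alpha)$ for limit $\alpha$, and $\zeta\times\alpha\cong\zeta$ for successor $\alpha$. Take $\eta=\zeta\times\omega$. $\square_{1.6}$

A *block* is a convex copy of $\eta$. Put $\Lambda=\eta\times\nu^+$. For any ordinal $\Omega$, every small suborder of $\eta\times\Omega$ embeds in $\eta$.

## §2 Lifting Automorphisms

For structures $P\subseteq M\subseteq N$ and $P\subseteq B\subseteq N$, consider the following property.

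$\otimes(P,M,B,N)$: if $g\in\mathrm{Aut}(M/P)$ and $b\subseteq M$ is small, then some automorphism of $N$ agrees with $g$ on $b$ and maps $B$ onto itself.

**2.1 Lemma.** Let $M\subseteq N$ be any structures of size $\nu^+$, written as continuous increasing unions of small substructures $M_i\subseteq N_i$. Assume:

- (a) every automorphism of $M$ extends to one of $N$;
- (b) every automorphism of each $M_i$ extends to one of $M$.

Then $\otimes(M_\delta,M,N_\delta,N)$ holds for a club of $\delta$.

*Proof.* Suppose it fails on a stationary set $S$. We build increasing continuous sequences of ordinals $\delta_j$ and automorphisms $\phi_j$ of $M_{\delta_j}$, for $j<\nu^+$.

Given $\phi_j$, extend it to $\phi\in\mathrm{Aut}(M)$. Suppose $\delta_j\in S$, as witnessed by $g,b$. The maps $\phi\restriction g(b)$ and $\phi g\restriction b$ cannot both extend to automorphisms $\psi_1,\psi_2$ of $N$ preserving $N_{\delta_j}$. If they did, $\psi_1^{-1}\psi_2$ would agree with $g$ on $b$. So, replacing $\phi$ by $\phi g$ if necessary, we may assume that $\phi\restriction(b\cup g(b))$ has no such extension.

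Choose $\delta_{j+1}>\delta_j$ so that $M_{\delta_{j+1}}$ is preserved by $\phi$ and, if $\delta_j\in S$, contains $b\cup g(b)$. Let $\phi_{j+1}$ be the restriction of $\phi$.

By (a), $\bigcup_j\phi_j$ extends to $\psi\in\mathrm{Aut}(N)$. For a club of $j$ we have $\delta_j=j$ and $\psi(N_j)=N_j$. Such a $j\in S$ contradicts the construction. $\square_{2.1}$

**2.2 Claim.** Assume $\otimes(P,M,B,N)$. Let $H$ be the group of those $g\in\mathrm{Aut}(M/P)$ that agree on each small set with some member of $\mathrm{Aut}(N/B)$.

1. $H$ is normal in $\mathrm{Aut}(M/P)$.
2. Let $P\subseteq P'\subseteq M$ with $P'$ small. If $\mathrm{Aut}(N/B)$ can move each small subset of $M$ into $P'$, then $\mathrm{Aut}(M/P')\subseteq H$.

*Proof.* An automorphism of $N$ preserving $B$ normalizes $\mathrm{Aut}(N/B)$. With $\otimes$, this gives (1).

For (2), let $g$ fix $P'$ and let $b$ be small. Take $\sigma\in\mathrm{Aut}(N/B)$ with $\sigma(b)\subseteq P'$. Take $\psi$ preserving $B$ and agreeing with $g$ on $P'\cup b$. Then $\psi\sigma^{-1}\psi^{-1}\sigma$ fixes $B$ pointwise and agrees with $g$ on $b$. $\square_{2.2}$

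**2.3 Definition.** Let $P$ be a small model and $A$ a small set. For large $M\ge P$, say that $A$ is *free from $M$ over $P$* if
$$b\equiv_{P'}b'\ \Rightarrow\ b\equiv_{P'A}b'$$
for all small $P'$ with $P<_*P'\le M$ and all small tuples $b,b'$ from $M$.

For small $B$, write $A\downarrow_PB$ if $A$ is free over $P$ from some large model containing $B$. For arbitrary $X$, write $A\downarrow_PX$ if this holds for every small $B\subseteq X$. The value of $\nu$ in this notation is always the size of the base.

Moving $B'$ into the witnessing large model gives *extension*: if $A\downarrow_PB$ and $B'\supseteq B$ is small, then $A'\downarrow_PB'$ for some $A'\equiv_{PB}A$.

**2.4 Claim.**

1. If $M\le N$ are large, with filtrations $\langle M_i\rangle,\langle N_i\rangle$, then $N_\delta$ is free from $M$ over $M_\delta$ for a club of $\delta$.
2. Let $I\subseteq I'$ be small orders, and let $Y_1,\dots,Y_m\subseteq I$ be disjoint blocks of $I'$, with $m\ge1$. Insert a copy of $\Lambda$ immediately after each $Y_k$, and let $W$ be the set of inserted points. Then $E(I')$ is free from $E(I\cup W)$ over $E(I)$.

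*Proof.* (1) Enlarging $N$, we may take $M=E(\Lambda)$ and $N=E(\Lambda+\Lambda)$. Take $M_\delta=E(\eta\times\delta)$ and $N_\delta=E(\eta\times\delta+\eta\times\delta)$. By 1.4, Lemma 2.1 applies. Fix $\delta$ in its club.

The model $P'=M_{\delta+1}$ satisfies 2.2(2), since $\eta\times[\delta,\beta)$ embeds in $\eta\times\{\delta\}$. Every small limit extension of $M_\delta$ in $M$ is an image of $P'$ under $\mathrm{Aut}(M/M_\delta)$. By normality, $H$ contains its pointwise stabilizer. This gives freeness.

(2) Replace each $Y_k$ by $\Lambda$ in both $I$ and $I'$, and apply (1) at some $\delta$ of cofinality $\omega$. Then $\eta\times\delta\cong\eta$, and the rest of $\Lambda$ is isomorphic to $\Lambda$. $\square_{2.4}$

In particular, $A\downarrow_PP$ always holds.

**2.5 Claim.** In the order $\eta+\Lambda+C$, with $C$ a block, put $P=E(\eta)$, $M=E(\eta+\Lambda)$ and $B=E(\eta+C)$. If $A\downarrow_PB$, then $A$ has a conjugate over $B$ inside $M$.

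*Proof.* Let $A$ be free over $P$ from a large $M'\ge B$. By 1.4, write $M'=E(L)$, where
$$L=\eta+\eta'+\sum_{i<\nu^+}C_i,$$
all summands are blocks, and $C_0=C$. The naturally enumerated models $B_i=E(\eta+C_i)$ are conjugate over $E(\eta+\eta')$, hence over $A$.

By $(U)_{\nu^+}$, we may assume $A\subseteq E(L+Z)$ for some ordinal $Z<\nu^+$. Append on the right a decreasing sequence $L'$ of blocks $C_i'$, for $i<\nu^+$. Put $B_i'=E(\eta+C_i')$.

By $(U)_{\nu^+}$ again, $A$ has a conjugate over $E(L+L')$ inside $E(L+L'+\nu^+)$. This conjugate uses a small set of indices. For large $i$, no such index lies in or between $C_i$ and $C_i'$. Hence $B\equiv_AB_i\equiv_AB_i'$.

Finally, $A\subseteq E(\eta+W)$ for a small $W$ lying between $\eta$ and $C_i'$. Embed $W$ in $\Lambda$ and send $C_i'$ to $C$. $\square_{2.5}$

A *standard square* is a quadruple $(P,A,B,Q)$ of models of one size such that $P<_*A$, $P<_*B$, $A\downarrow_PB$, and $Q$ is limit over a model containing $A\cup B$.

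**2.6 Conclusion.**

1. $\downarrow$ is symmetric on small sets.
2. Given two standard squares, every isomorphism $(P,B)\to(P',B')$ extends to an isomorphism of the squares.

*Proof.* (1) If $A\downarrow_PB$, enlarge $B$ to a limit extension of $P$ inside the witnessing model. By 2.5 and 2.4(2), $B$ is free from a large model containing $A$.

(2) We may assume that $(P,B)=(P',B')$ is as in 2.5 and that $A,A'\le M$. Take a small $A''\le M$ limit over a model containing both.

Choose $P<_*P_1<_*A$. Then $A\cong A''$ over $P_1$, and this isomorphism is elementary over $B$ because $B$ is free from $M$. The same holds for $A'$, so we may assume $A=A'$. By 1.4, both $Q$ and $Q'$ are isomorphic over $A\cup B$ to a common limit extension. $\square_{2.6}$

A *pair* is $(M,N)$ with $M<_*N$ of equal size. We view it as $N$ with a predicate for $M$. A small pair $(P,B)$ is *regular in* a large pair $(M,N)$ if $P\le M$, $B\le N$ and $B\downarrow_PM$.

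**2.7 Conclusion.** An isomorphism between regular subpairs of two large pairs extends to an isomorphism of the large pairs.

*Proof.* By 2.4(1), each large pair is the union of a continuous chain of small pairs that starts with the given one and whose steps are standard squares. Apply 2.6(2) at each step. $\square_{2.7}$

## §3 Uniqueness of Independent Amalgams

By 2.6, an automorphism of one side of a standard square extends to the square. If it fixes the base, we want an extension fixing the other side. To make successive approximations converge, we first need 2.2 for pairs.

**3.1 Definition.** A *marked order* $K$ has each point declared lower or upper. Let $K^-$ be its lower part, and put $\mathbf E(K)=(E(K^-),E(K))$.

A *layout* is a marked order $I$ written as a finite sum of blocks. Each block is wholly lower or wholly upper, and some blocks are declared *active*. We require:

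- there are an active lower block and an active upper block;
- each maximal run of upper blocks is immediately preceded by an inactive lower block.

After each active block insert a copy of $\Lambda+\eta$ with the same mark, and call the result $J'$. Let $J$ consist of $I$ and the inserted copies of $\Lambda$. Let $I'$ consist of $I$ and the inserted final copies of $\eta$. Let $H_I$ be the group defined in 2.2 for $(\mathbf E(I),\mathbf E(J),\mathbf E(I'),\mathbf E(J'))$.

**3.2 Claim.** Let $I$ be a layout.

1. If $K$ is small and $I\subseteq K\subseteq J$, then $\mathbf E(K)$ is regular in $\mathbf E(J)$. The same holds with $J'$ for $J$.
2. $H_I$ is normal in $\mathrm{Aut}(\mathbf E(J)/E(I))$.
3. Suppose $I\subseteq K\subseteq J$ and $K\setminus I$ has exactly $\nu$ lower and $\nu$ upper points. Then $\mathrm{Aut}(\mathbf E(J)/E(K))\subseteq H_I$.

*Proof.* (1) The upper points of $K$ form finitely many intervals. Each embeds in $\Lambda$ and immediately follows an inactive lower block. Apply 2.4(2), with these intervals as the inserted points, and then symmetry.

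(2) For a well-order $\Omega$, let $I[\Omega]$ be $I$ with each active block replaced by $\eta\times\Omega$. The proof of (1) also gives regularity of the small subpairs of $\mathbf E(I[\Omega])$ and $\mathbf E(I[\Omega+\Omega])$ used below.

Apply 2.4(1), with $\nu^+$ in place of $\nu$, to the pair $\mathbf E(I[\nu^{++}])$. We obtain $\Omega<\nu^{++}$ of cofinality $\nu^+$ such that
$$\mathbf M=\mathbf E(I[\Omega])\quad\text{and}\quad\mathbf N=\mathbf E(I[\Omega+\Omega])$$
form a standard square. By 2.6(2), automorphisms of $\mathbf M$ extend to $\mathbf N$.

Write $\Omega$ as a continuous increasing union of small sets $a_i$ with strictly increasing suprema. By 2.7, automorphisms of $\mathbf E(I[a_i])$ extend to $\mathbf M$. So 2.1 gives $a=a_\delta$, with $\mathrm{cf}(\delta)=\omega$, such that
$$\otimes\bigl(\mathbf E(I[a]),\mathbf M,\mathbf E(I[a+a]),\mathbf N\bigr).$$
Choose $w\subseteq\Omega$ above $a$, of order type $\nu^+$. Since $\eta\times a\cong\eta$, we may identify $I,J,I',J'$ with
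$$I[a],\quad I[a\cup w],\quad I[a+a],\quad I[(a\cup w)+a].$$

Let $g\in\mathrm{Aut}(\mathbf E(J)/E(I))$ and let $b$ be small. Restrict $g$ to an automorphism of a small $\mathbf E(K)$ containing $b\cup E(I)$. Extend this restriction to $\mathbf M$ by 2.7. Then some $\psi\in\mathrm{Aut}(\mathbf N)$ preserves $E(I')$ and agrees with $g$ on $b$. By 2.7, $\mathbf N\cong\mathbf E(J')$ over $E(K\cup I')$. Transporting $\psi$ along this isomorphism proves
$$\otimes(\mathbf E(I),\mathbf E(J),\mathbf E(I'),\mathbf E(J')).$$
Now use 2.2(1).

(3) Let $K_0$ be $I$ together with the first block of each inserted $\Lambda$. Any small subset of $J$ embeds in $K_0$ over $I'$. By (1) and 2.7, $E(K_0)$ satisfies 2.2(2). By 2.6(2) and 2.7, some automorphism of $\mathbf E(J)$ over $E(I)$ takes $E(K_0)$ to $E(K)$. Use normality. $\square_{3.2}$

**3.3 Claim.** Let $I$ be a layout. Split one active lower block and one active upper block as $\eta+\eta$, and obtain $X\subseteq I$ by deleting the two second halves. Let $B$ be the second block of one of the inserted copies of $\Lambda$. Then every $f\in\mathrm{Aut}(\mathbf E(J)/E(I))$ agrees on $E(X\cup B)$ with a member of $H_I$.

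*Proof.* Since $\eta+\Lambda\cong\Lambda$, the order $X$ is a layout with the same $J$ and $J'$. By 3.2(3) for $X$, with $K=I$, we have $f\in H_X$. Let $C$ be the inserted block following the copy of $\Lambda$ that contains $B$. Then some $\psi\in\mathrm{Aut}(\mathbf E(J'))$ agrees with $f$ on $E(I\cup B)$ and fixes $E(X\cup C)$ pointwise.

Choose a small $K$ with $I\cup B\subseteq K\subseteq J$ and $f(E(I\cup B))\subseteq E(K)$. In the same copy of $\Lambda$, choose a block $B'$ of successor index beyond all points of $K$ in that copy. By 2.7, the isomorphism $K\cup C\to K\cup B'$ over $K$ extends to an isomorphism $\tau:\mathbf E(J')\to\mathbf E(J)$. The map $k=\tau\psi\tau^{-1}$ agrees with $f$ on $E(I\cup B)$ and fixes $E(X\cup B')$ pointwise.

Let $\rho\in H_I$ be induced by an order automorphism of that copy of $\Lambda$ taking $B$ onto $B'$. By normality, $k\rho^{-1}k^{-1}\rho\in H_I$. This map agrees with $f$ on $E(X\cup B)$. $\square_{3.3}$

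**3.4 Main Claim.** If $A\equiv_PA'$, $A\downarrow_PB$ and $A'\downarrow_PB$, all small, then $A\equiv_{PB}A'$.

*Proof.* By extension and 2.5, we may assume that $P,B,M$ are as in 2.5 and $A,A'\subseteq M$. An automorphism of $M$ over $P$ takes $A$ to $A'$. It preserves a small limit extension of $P$ containing them.

It is therefore enough to prove that an automorphism of one side of a standard square, fixing the base, is elementary over the other side. By 2.6(2), we may choose the square.

Changing notation, consider the sum of blocks
$$R_0+R_1+B+C+\sum_{k<\omega}T_k .$$
For $u\subseteq\omega$, let $I(u)=R_0\cup R_1\cup\bigcup_{k\in u}T_k$, and put $I=I(\omega)$. Let $M_B(u)=E(I(u)\cup B)$, and define $M_C(u)$ and $M_{BC}(u)$ likewise. We omit $u$ when $u=\omega$. By 2.4(2), $M_B$ and $M_C$ are independent over $E(I)$. Fix $f\in\mathrm{Aut}(M_B/E(I))$.

Put $u_n=[0,n+1]\cup[5n+5,5n+8]$. Call an embedding $e:M_B\to\mathfrak C$ over $E(I)$ *$n$-correct* if it is the identity on $M_B(u_n)$ and
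$$e(M_B)\downarrow_{M_B}M_{BC}.$$

We shall make $I$ a layout in several ways, always with $R_1$ active. Each time, $B$ is the second block of the $\Lambda$ inserted after $R_1$, and $C$ is the block following that $\Lambda$. By 2.4(2), the displayed independence holds whenever $e(M_B)\subseteq E(J)$.

$(*)_1$ There is $h\in\mathrm{Aut}(\mathfrak C/M_C)$ such that $hf$ is $0$-correct.

Use the layout with successive blocks
$$R_0,\quad R_1,\quad T_0+\dots+T_9,\quad T_{10}+T_{11},\quad T_{12},\quad\sum_{k\ge13}T_k .$$
The first, fourth and fifth are lower. The second, fourth and sixth are active. Let $X$ omit $T_{11}$ and $\sum_{k\ge14}T_k$.

Here $f$ is an automorphism of $\mathbf E(I\cup B)$, so it extends to $\mathbf E(J)$. Take $g\in H_I$ from 3.3. Take $\psi\in\mathrm{Aut}(\mathbf E(J')/E(I'))$ agreeing with $g$ on $M_B\cup g^{-1}(M_B)$. Let $h$ extend $\psi^{-1}$.

$(*)_2$ If $e$ is $n$-correct, there is $h\in\mathrm{Aut}(\mathfrak C)$ fixing $M_C\cup M_{BC}([0,n])$ pointwise such that $he$ is $(n+1)$-correct.

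Put $z=5n+5$ and use this layout:

| Block | Mark | Active |
|---|---|---|
| $R_0$ | lower | no |
| $R_1$ | lower | yes |
| $T_0+\dots+T_n$ | lower | no |
| $V_1=T_{n+1}+\dots+T_{z-1}$ | upper | no |
| $T_z+T_{z+1}$ | lower | yes |
| $T_{z+2}$ | lower | no |
| $V_2=\sum_{k\ge z+3}T_k$ | upper | yes |

Let $X$ omit $T_{z+1}$ and $\sum_{k\ge z+9}T_k$. Then $I(u_{n+1})\subseteq X$.

Let $S,S'$ be the first two blocks inserted after $V_2$. By $n$-correctness and 2.6(2), we may compose $e$ with an automorphism over $M_{BC}$ and assume $e(M_B)\le E(I\cup B\cup S)$. By 1.4, extend $e$ to an automorphism of $E(I\cup B\cup S\cup S')$. This fixes the lower model pointwise, since that model lies in $M_B(u_n)$. So $e$ extends to an automorphism of $\mathbf E(J)$. By 3.3, some $g\in H_I$ agrees with $e$ on $E(X\cup B)$.

Choose an order automorphism $\pi$ of $J'$ that preserves $V_1$ and $V_2$, is the identity elsewhere, and satisfies
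$$\pi(T_{n+1}+T_{n+2})=T_{n+1},\qquad \pi(T_{z+3}+\dots+T_{z+8})=T_{z+3}.$$
Write $\pi$ also for $E(\pi)$. Let $b\subseteq E(J)$ be small, contain $M_B\cup e(M_B)$, and be closed under $g^{\pm1}$ and $\pi^{\pm1}$. Take $\psi\in\mathrm{Aut}(\mathbf E(J')/E(I'))$ agreeing with $g$ on $b$. Put
$$c=\psi\pi^{-1}\psi^{-1}\pi .$$
Then:

- $c$ fixes $E(I')\supseteq M_C$ pointwise, because $\psi$ fixes it pointwise and $\pi$ preserves it.
- $c$ fixes the lower model of $\mathbf E(J')$ pointwise, because $\pi$ fixes it pointwise and $\psi$ preserves it. This model contains $M_{BC}([0,n])$.
- $c$ agrees with $e$ on $M_B(u_{n+1})$. Indeed, $\pi$ maps this model into $M_B([0,n+1]\cup\{z+3\})$, where $\psi=e=\mathrm{id}$.
- $c$ preserves $b$, so $c^{-1}e(M_B)\subseteq E(J)$.

Thus any $h$ extending $c^{-1}$ proves $(*)_2$.

By $(*)_1$ and $(*)_2$, there are $\sigma_n\in\mathrm{Aut}(\mathfrak C/M_C)$ such that $\sigma_n^{-1}f$ is $n$-correct and $\sigma_{n+1}$ agrees with $\sigma_n$ on $M_{BC}([0,n])$. The union of the maps $\sigma_n\restriction M_{BC}([0,n])$ is an embedding of $M_{BC}$ extending $f\cup\mathrm{id}_{M_C}$. It is elementary by 1.4. $\square_{3.4}$

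We refer to 3.4 as *uniqueness*. It implies that if $A\downarrow_PB$ and $A'\downarrow_{P'}B'$ are models, then isomorphisms $A\to A'$ and $B\to B'$ extending one isomorphism $P\to P'$ have elementary union.

## §4 Forking and Rank

**4.1 Claim.** The following hold for small sets and small models.

1. For $P\le P'$: $A\downarrow_PP'B$ if and only if $A\downarrow_PP'$ and $A\downarrow_{P'}B$.
2. If $A\downarrow_Pbb'$ and $b\equiv_Pb'$, then $b\equiv_{PA}b'$.
3. If $A\downarrow_PB$ and $D\downarrow_PAB$, then $A\downarrow_PBD$.
4. If $a$ is finite and $\langle P_i:i\le\delta\rangle$ is fast, with $\delta$ limit, then $a\downarrow_{P_i}P_\delta$ for some $i<\delta$.

*Proof.* (1) The forward direction follows from the definition and 1.4(2). Conversely, take $A'\equiv_PA$ with $A'\downarrow_PP'B$. Apply uniqueness over $P$, and then over $P'$.

(2) Use symmetry and uniqueness.

(3) By extension, choose a model $B'\supseteq PB$ with $A\downarrow_PB'$ and $D\downarrow_PAB'$. Then $A\downarrow_{B'}D$. Use (1).

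(4) After interleaving as in 1.4(4), we may take $P_i=E(\eta\times(1+i))$. By $(U)_\nu$, we may take $a\in E(\eta\times\delta+\eta)$. Since $a$ uses finitely many indices, 2.4(2) applies at some successor $i$. $\square_{4.1}$

**4.2 Claim.** Let $M$ be a model of size $\nu'>\nu$, and let $A,A'$ be small tuples.

1. If $A\equiv_PA'$ for all small $P\le M$, then $A\equiv_MA'$.
2. For small $P\le M$, some conjugate of $A$ over $P$ is independent from $M$ over $P$. Its type over $M$ is unique. Hence, if $A\downarrow_PM$ and $A\downarrow_PM'$, every isomorphism $M\to M'$ over $P$ is elementary over $A$.
3. Suppose $P\le M\le N$, $\|N\|=\nu'$ and $A\downarrow_PM$. Then $A\downarrow_PN$ if and only if $A\downarrow_MN$.

*Proof.* (1) By iteration, we may assume $\nu'=\nu^+$. Take a large pair $(M,N)$ containing $A,A'$. Filter it with standard squares as steps, so that some automorphism of $N_0$ over $M_0$ sends $A$ to $A'$. By uniqueness and 1.4, an automorphism of $N_i$ over $M_i$ extends to one of $N_{i+1}$ over $M_{i+1}$. Take unions.

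(2) Write $P=E(\eta)$ and $M=E(\eta+\nu')$, and use 2.4(2) for existence. The type is unique by 3.4 and (1).

(3) Take $N^*\ge N$ of size $\nu'^+$ and $A'\equiv_MA$ with $A'\downarrow_PN^*$. By (2), automorphisms of $N^*$ over $P$ are elementary over $A'$. So $A'$ is free from $N^*$ over $M$. Each of the two conditions is now equivalent to $A\equiv_NA'$. $\square_{4.2}$

We say that $\mathrm{tp}(A/X)$ *forks over* $P$ if $A\downarrow_PX$ fails. We write $p_M$ for the nonforking extension of $p$ to $M$.

For finite $a$ and a model $P$ of size $\mu$, let $r(a/P)$ be the foundation rank for forking extensions among models of size $\mu$. For standard $M\le N$ of any size and finite $a\in N$, put
$$r(a/M)=\min\{r(a/P):P\le M\text{ standard of size }\mu\}.$$
Here each type is computed in a standard submodel of $N$ of size $\mu$.

**4.3 Claim.**

1. The rank is ordinal valued and takes at most $\mu$ values.
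2. For models $M\le N$ of equal size, $a\downarrow_MN$ if and only if $r(a/M)=r(a/N)$.
3. $r(a/M)=0$ if and only if $a\in M$.
4. If a standard $M$ is the union of a chain of standard $M_k$ of size $>\mu$, then $r(a/M)=r(a/M_k)$ for some $k$.

*Proof.* Work first in size $\mu$. Given $a$ and $P$, 4.1(4) gives $P_0<_*P$ with $a\downarrow_{P_0}P$. Suppose $P<_*P'$ and $a\downarrow_PP'$. By 4.1(2), an isomorphism $P\to P'$ over $P_0$ is elementary over $a$. So a type is conjugate to its nonforking extension to any limit extension.

An infinite forking sequence would therefore give one in which forking steps alternate with limit steps. Moving the models, we may assume that one tuple realizes all its types. This contradicts 4.1(4). There are at most $\mu$ types over $P$, so (1) follows. The conjugacy also gives (2) in size $\mu$, and 4.2(3) gives it in general.

For (3), suppose $r(a/P)=0$. Then $a\downarrow_{P_0}Pa$. Some $a'\in P$ is conjugate to $a$ over $P_0$, and 4.1(2) forces $a'=a$. The converse is clear.

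For (4), let $P\le M$ attain the minimum. If the chain has cofinality $>\mu$, then $P$ lies in some $M_k$. Otherwise, pass to a cofinal subchain, cover $P$ by a fast chain of models $P_k\le M_k$ of size $\mu$, and use 4.1(4). $\square_{4.3}$

The next claim corresponds to the theorems on unions of saturated models in [Sh:394, §6] and [VD].

**4.4 Claim.** The union of a chain of fewer than $\nu^{++}$ large models is a large model.

*Proof.* We use induction on $\nu$. Let $M=\bigcup_{k<\sigma}M^k$, with $\sigma$ regular. If $\sigma=\nu^+$, then $M$ is the union of a fast chain of small models.

Suppose $\sigma\le\nu$. Filter each $M^k$ and pass to a common club, so that $M^k_i$ increases with $k$. Put $M_i=\bigcup_kM_i^k$. Every embedding of $M_i$ into $\mathfrak C$ is elementary. For $\nu=\mu$ this is 1.1(3)(b), and otherwise it follows from the induction hypothesis.

$(*)$ Every $a\in\mathfrak C$ is conjugate over $M_i$ to an element of $M$.

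To see this, cover $M_i$ by the union $P$ of a fast chain of small models $P_k\le M^k$. Choose $k$ with $a\downarrow_{P_k}P$. By 2.4(1), choose a small $P'$ with $P_k\le P'\le M^k$ and $P\downarrow_{P'}M^k$. Take $a'\in M^k$ with $a'\equiv_{P_k}a$ and $a'\downarrow_{P_k}P'$. Then $a'\downarrow_{P_k}P$, so $a'\equiv_Pa$.

Now build a fast chain $\langle N_j:j<\nu^+\rangle$ of small models and a continuous increasing chain of embeddings $e_j:M_{i_j}\to N_j$, with $i_j$ strictly increasing. Since $e_j$ is elementary, $(*)$ lets us put any prescribed element of $N_j$ in the range of $e_{j+1}$. With bookkeeping, $\bigcup e_j$ maps $M$ onto the standard model $\bigcup N_j$. $\square_{4.4}$

## §5 Domination and Finite Character

In this section, $a,b,c,d$ denote finite tuples.

**5.1 Definition.** Let $M\le N$ be models of equal size, with $a\in N$.

1. $(M,N,a)$ is *dominated* if $a\downarrow_MX$ always implies $N\downarrow_MX$.
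2. A large triple $(M,N,a)$ is *primary* if for each small $A\subseteq N$ there is a small dominated $(P,Q,a)$ with $A\cap M\subseteq P\le M$ and $A\subseteq Q\le N$.

**5.2 Claim.**

1. Given a small model $P$ and $a$, there are large $M\le N$ with $P\le M$, $a\in N$ and $a\downarrow_PM$, such that $(M_i,N_i,a)$ is dominated for a club of $i$.
2. Let $\langle P_i:i\le\delta\rangle$ and $\langle Q_i:i\le\delta\rangle$ be fast chains of small models, with $a\downarrow_{P_0}P_i$ for all $i$. If the non-limit triples $(P_i,Q_i,a)$ are dominated, then all are.
3. If $(M^k,N^k,a)$ is a chain of fewer than $\nu^{++}$ primary triples and $a\downarrow_{M^0}M^k$ for all $k$, then its union is primary.
4. For every model $M$ of size $>\mu$ and every $a$, there is a dominated $(M,N,a)$.
5. For every large $M$ and every $a$, there is a primary $(M,N,a)$. Primary triples are dominated.

*Proof.* (1) Build continuous chains $M_i\le N_i$ with limit steps, such that $M_0=P$, $a\in N_0$ and $a\downarrow_PM_i$. At limits use 4.1(4). Whenever $(M_i,N_i,a)$ is not dominated, include a witness in $M_{i+1}$, so that $N_i\downarrow_{M_i}M_{i+1}$ fails. By 2.4(1), there is a club on which this never happens.

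(2) We use induction on $\delta$. Take $(M,N,a)$ from (1) for $P_0$. We build an embedding $e$ of $(P_\delta,Q_\delta)$ into $(M,N)$ over $P_0a$.

Given $e\restriction Q_i$, choose a new, larger index $j_i$ in the club with $e(P_i)\le M_{j_i}$ and $e(Q_i)\le N_{j_i}$. Since the chain is fast, $e\restriction P_i$ extends to $e':P_{i+1}\to M$ with range containing $M_{j_i}$. By domination and uniqueness, $e\cup e'$ is elementary. Extend it to an embedding $Q_{i+1}\to N$.

For $j=\sup j_i$, we get $e(P_\delta)=M_j$ and $e(Q_\delta)\le N_j$. So $(P_\delta,Q_\delta,a)$ is dominated.

In particular, the filtrations of a primary triple consist of dominated triples on a club.

(3) The unions are models by 4.4. If the length has cofinality $\nu^+$, the claim is immediate. Otherwise, cover a given small set by fast chains of small dominated triples, the $k$-th chosen inside $(M^k,N^k)$. Apply (2).

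(4) Part (1), applied in size $\|M\|$, gives a dominated $(M',N',a)$ with $a\downarrow_MM'$. Choose $P\le M$ of size $\mu$ with $a\downarrow_PM$. By 4.2, $M'$ can be moved onto $M$ over $Pa$.

(5) Existence follows from (1) and 4.2(2). Let $(M,N,a)$ be primary and let $(M,N',a)$ be dominated. It suffices to embed $N$ in $N'$ over $Ma$. Use a filtration by dominated triples. If $e:N_i\to N'$ fixes $M_ia$, then $e\cup\mathrm{id}_{M_{i+1}}$ is elementary by domination and uniqueness. So it extends to an embedding $N_{i+1}\to N'$. $\square_{5.2}$

**5.3 Claim.** Let $(M,M^1,a)$ and $(M,M^2,b)$ be primary, with $a\downarrow_Mb$. Then $M^1\downarrow_MM^2$, and there is $Q$ such that $(M^1,Q,b)$ and $(M^2,Q,a)$ are both primary.

*Proof.* Applying domination twice gives the independence.

Fix filtrations for which $(M_i,M_i^1,a)$ and $(M_i,M_i^2,b)$ are dominated and $ab\downarrow_{M_0}M$. We build a fast chain of small models $Q_i$ and continuous increasing embeddings $e_i^\ell:M_i^\ell\to Q_i$. The two embeddings agree on $M_i$, and their images are independent over the image of $M_i$. By domination, this independence only concerns the images of $a$ and $b$. It therefore persists at limits by 4.1(4).

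At stage $i$, regard the embeddings as inclusions. Suppose $(M_i^1,Q_i,b)$ is not dominated. Choose a witness $M'$ that is limit over $M_i^1$, and let $e^1_{i+1}$ map $M^1_{i+1}$ onto $M'$. Since $b\downarrow_{M_i}M'$, domination and uniqueness make $e_i^2\cup(e^1_{i+1}\restriction M_{i+1})$ elementary. Extend it to $e^2_{i+1}$.

If that triple is dominated but $(M_i^2,Q_i,a)$ is not, proceed symmetrically. If both are dominated, use any small $M'$ limit over $M_i^1$ with $b\downarrow_{M_i^1}M'$.

By 2.4(1), both triples are dominated on a club. By 4.2(3) and domination, the final images of $M^1$ and $M^2$ are independent over the image of $M$. So $e^1\cup e^2$ is elementary, and we can pull back $\bigcup Q_i$. $\square_{5.3}$

Types $p,q$ of finite tuples over large models are *orthogonal* if all realizations of $p_Q$ and $q_Q$ are independent over $Q$. Here $Q$ is a large model containing both domains. By 4.2(2), the choice of $Q$ does not matter. Write $p\perp M$ if $p$ is orthogonal to every such type over $M$.

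**5.4 Claim.** Let $M\le N$ and $M\le M'$ be large, with $N\downarrow_MM'$. If $p$ is a type over $N$ and $p\perp M$, then $p\perp M'$.

*Proof.* Let $q$ be a type over $M'$. Choose small $P\le N$ and $P'\le M'$ over which $p$ and $q$, respectively, do not fork. By 2.4(1) and 4.2(3), $P\downarrow_{P_0}M'$ for some small $P_0\le M$.

Now $P'$ has a conjugate over $P_0$ inside $M$. By 4.1(2), it is also a conjugate over $P$. An automorphism witnessing this preserves the nonforking extensions of $p$. It takes those of $q$ to nonforking extensions of a type over $M$. $\square_{5.4}$

A *tower over* a large $M$ is an increasing continuous chain $\langle N_\xi:\xi\le\alpha\rangle$ of large models with $N_0=M$, together with tuples $a_\xi$. Each $(N_\xi,N_{\xi+1},a_\xi)$ must be primary, and each $a_\xi$ must be of one of two kinds:

- *first kind:* $a_\xi\downarrow_MN_\xi$;
- *second kind:* $\mathrm{tp}(a_\xi/N_\xi)\perp M$.

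**5.5 Claim.** Every large limit extension of a large $M$ is the top of a tower over $M$.

*Proof.* Any $c$ can be added to a tower in finitely many steps. If $\mathrm{tp}(c/N_\xi)\perp M$, take $a_\xi=c$. Otherwise, take $a_\xi$ of the first kind that is not independent from $c$ over $N_\xi$. This lowers the rank of $c$.

By 4.4, we can therefore continue any tower until its top contains a given limit extension of the old top. Do this $\omega$ times. The resulting top is limit over $M$. Apply 1.4(1). $\square_{5.5}$

**5.6 Theorem.** Let $M<_*N$ and $M\le N'$ be large. If $c\downarrow_MN'$ for every finite $c\in N$, then $N\downarrow_MN'$.

*Proof.* By extension and transitivity, we may assume $M<_*N'$. Write $N$ and $N'$ as tops of towers $(N_\xi,a_\xi)$ and $(N'_\zeta,b_\zeta)$. By the hypothesis and repeated use of 4.1(3), each tuple of the first kind is independent over $M$ from any finitely many others in the two towers.

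A *grid* is an array of large models $Q_{\xi,\zeta}$, increasing and continuous in each index, such that:

- $Q_{\xi,0}=N_\xi$ and $Q_{0,\zeta}=N'_\zeta$;
- $(Q_{\xi,\zeta},Q_{\xi+1,\zeta},a_\xi)$ and $(Q_{\xi,\zeta},Q_{\xi,\zeta+1},b_\zeta)$ are primary;
- $a_\xi\downarrow_{N_\xi}Q_{\xi,\zeta}$ and $b_\zeta\downarrow_{N'_\zeta}Q_{\xi,\zeta}$.

Consider a grid defined as far as $(\xi,\zeta)$.

$(*)_1$ Let $d$ consist of finitely many tuples of the first kind among the $a_{\xi'}$ with $\xi'\ge\xi$ and the $b_{\zeta'}$ with $\zeta'\ge\zeta$. Then $d\downarrow_MQ_{\xi,\zeta}$.

We use induction along the path from $(0,0)$ through $(\xi,0)$ to $(\xi,\zeta)$. At limits use 4.3. Consider a step $(Q,Q',c)$, with $d\downarrow_MQ$. If $c$ is of the second kind, then $c\downarrow_Qd$ by orthogonality. If $c$ is of the first kind, then $cd\downarrow_MQ$ by induction and $c\downarrow_Md$. So again $c\downarrow_Qd$, by 4.1. Domination gives $d\downarrow_QQ'$.

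$(*)_2$ If also $N_\xi\downarrow_MN'_\zeta$, then $a_\xi\downarrow_{Q_{\xi,\zeta}}b_\zeta$.

If both tuples are of the first kind, use $(*)_1$ and 4.1. Otherwise use 5.4.

Now take a copy $N''$ of $N'$ over $M$, with its tower, such that $N\downarrow_MN''$. Let $e:N''\to N'$ be the isomorphism. Build a grid for $(N,N'')$ row by row. Use $(*)_2$ and 5.3 at successor positions, and use 4.3, 4.4 and 5.2(3) at limits.

At the same time, build increasing embeddings $g_{\xi,\zeta}:Q_{\xi,\zeta}\to\mathfrak C$ extending $\mathrm{id}_{N_\xi}\cup(e\restriction N''_\zeta)$. Their images form a partial grid for $(N,N')$, and the existence of $g_{\xi,\zeta}$ shows that $N_\xi\downarrow_MN'_\zeta$. So $(*)_2$ applies to the image grid too. By 5.3 and uniqueness, $g_{\xi+1,\zeta}\cup g_{\xi,\zeta+1}$ is elementary. Extend it to $g_{\xi+1,\zeta+1}$. At limits take unions.

The last embedding extends $\mathrm{id}_N\cup e$. Hence $N\downarrow_MN'$. $\square_{5.6}$

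# PART II

## §6 Going Up

Models are no longer assumed to be standard or to lie in $\mathfrak C$.

**6.1 Definition.** Let $(\mathfrak K,E)$ be $\mu$-good.

1. A *span* is a three-sorted structure $\mathbf S=(M,N^1,N^2)$ with $M\le N^\ell$ for $\ell=1,2$. Each $N^\ell$ also carries arbitrary $n$-ary relations $R_{n,\alpha}$, where $\alpha$ ranges over the values of $r$. Order spans by substructure together with $\le$ in each sort. This gives an AEC $\mathfrak K^\vee$ with Löwenheim–Skolem number at most $\mu$.
2. A span with standard components is *ranked* if $R_{n,\alpha}(c)$ holds exactly when $r(c/M)=\alpha$.
3. Take $\eta$ from 1.6 for $\nu=\mu$. Let $E^\vee(I)$ be the ranked span
$$\bigl(E(I+\eta),\ E(I+\eta+I),\ E(I+\eta+I)\bigr).$$

To see that $E^\vee$ is a functor, let $c\in E(s+\eta+t)$ with $s,t$ finite. By 2.4(2) and symmetry, $r(c/E(J+\eta))=r(c/E(s+\eta))$ for every $J\supseteq s$.

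Whenever 1.4 applies in a size $\rho\ge\mu^+$, the standard spans of size $\rho$ are exactly the ranked spans with $M<_*N^1$ and $M<_*N^2$, all three of size $\rho$.

**6.2 Claim.** $(\mathfrak K^\vee,E^\vee)$ is $\mu^+$-good.

*Proof.* Fix $\rho\in[\mu^+,\mu^{+\omega})$, and consider spans with standard components of size $\rho$. Call a ranked span $\mathbf S'$ a *canonical extension* of $\mathbf S$ if $M<_*M'$ and, for each $\ell$:

- $N^\ell\downarrow_MM'$ inside $N'^\ell$;
- $N'^\ell$ is limit over a model containing $N^\ell\cup M'$.

Canonical extensions exist and are standard. By uniqueness and 1.4, any two are isomorphic over $\mathbf S$. If $\mathbf S$ is ranked, then $\mathbf S\le\mathbf S'$ by 4.3(2).

Let $\mathbf S\le\mathbf S'$ be standard. Ranks are preserved, so 4.3(2) and 5.6 give $N^\ell\downarrow_MM'$. By transitivity, a canonical extension of $\mathbf S'$ is a canonical extension of $\mathbf S$. Also, $E^\vee(J)$ is a canonical extension of $E^\vee(I)$ when $|I|=|J\setminus I|=\rho$. This proves $(U)_\rho$.

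For 1.1(3)(b), let $\mathbf S=\bigcup_k\mathbf S_k$ have size $\mu^+$, with each $\mathbf S_k$ standard. Its components are standard by 4.4. Let $\mathbf S'\ge\mathbf S$ be standard of size $\mu^+$. Extending it, we may assume $M<_*M'$.

As above, $N_k^\ell\downarrow_{M_k}M'$ for each $k$. By symmetry and 4.3(4), $d\downarrow_MN^\ell$ for every finite $d\in M'$. By 5.6, $M'\downarrow_MN^\ell$. So $\mathbf S'$ lies in a canonical extension of $\mathbf S$, and these are all isomorphic over $\mathbf S$. $\square_{6.2}$

**6.3 Theorem.** If $(\mathfrak K,E)$ is $\mu$-good, then $(U)_\theta$ holds for every $\theta\ge\mu$. Moreover, the type of a finite tuple over a standard model, computed in a standard extension, is determined by its restrictions to standard submodels of size $\mu$.

*Proof.* We use induction on $\theta$, simultaneously for $\mathfrak K,\mathfrak K^\vee,\mathfrak K^{\vee\vee},\dots$. All these classes are good by 6.2, so it is enough to give the step for $\mathfrak K$. Below $\mu^{+\omega}$, use the definition and 4.2(1). So let $\theta\ge\mu^{+\omega}$.

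$(*)$ Let $M$ be standard of size $\theta$. For $\ell=1,2$, let $M\le E(K^\ell)\le N^\ell=E(J^\ell)$, where $|J^\ell|=|J^\ell\setminus K^\ell|=\theta$. Then $N^1\cong N^2$ over $M$.

This implies $(U)_\theta$: take $N^1$ limit over the given extension of $E(I)$, and take $N^2=E(J)$.

To prove $(*)$, let $\mathbf S$ be the ranked span $(M,N^1,N^2)$. Take a continuous chain $\langle\mathfrak B_i:i<\theta\rangle$ of elementary submodels of a sufficiently large $H(\lambda^*)$, containing these data, such that
$$\|\mathfrak B_i\|=|i|+\mu^+,\qquad i\cup\mu^+\subseteq\mathfrak B_i,\qquad \mathfrak B_i\in\mathfrak B_{i+1}.$$
Put $\mathbf S_i=(M_i,N_i^1,N_i^2)=\mathbf S\cap\mathfrak B_i$.

Each $\mathbf S_i$ is ranked. Indeed, for $c\in\mathfrak B_i$, a submodel attaining $r(c/M)$ can be found in $\mathfrak B_i$. So $\mathbf S_i$ is a standard span. Also, $N^\ell_{i+1}$ is limit over
$$E\bigl((J^\ell\cap\mathfrak B_i)\cup(K^\ell\cap\mathfrak B_{i+1})\bigr),$$
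which contains $N_i^\ell\cup M_{i+1}$.

We build continuous increasing isomorphisms $g_i:N_i^1\to N_i^2$ over $M_i$. Any $g_0$ will do. Given $g_i$, there is an isomorphism $e:\mathbf S_i\to E^\vee(A)$, for some order $A$, whose components satisfy $e^1=e^2g_i$. By the induction hypothesis for $\mathfrak K^\vee$, it extends to an embedding $\mathbf S_{i+1}\to E^\vee(A')$ for some $A'\supseteq A$ of the same size.

Thus $N^1_{i+1}$ and $N^2_{i+1}$ embed in the single model $E(A'+\eta+A')$. These embeddings identify $N_i^1\cup M_{i+1}$ with $N_i^2\cup M_{i+1}$ through $g_i\cup\mathrm{id}$. By 1.4, that map extends to an isomorphism $g_{i+1}$. The union of the $g_i$ proves $(*)$.

Finally, suppose finite tuples $c^\ell\in E(K^\ell)$ have the same restrictions of size $\mu$. Put them in $\mathfrak B_0$. By 4.2(1), we can choose $g_0$ with $g_0(c^1)=c^2$. $\square_{6.3}$

## §7 Categoricity

**7.1 Context.** Through 7.5, $\mathfrak K$ is as in 0.1 and has joint embedding, and $E$ is as in 1.2. We work in the usual monster model of $\mathfrak K$.

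**7.2 Claim.** Every model embeds in a standard model, and standard models of size $>\kappa$ are saturated. Types of finite tuples over standard models are determined by their restrictions of size $\kappa$.

*Proof.* By induction on $\theta\ge\kappa$, each model of size $\theta$ embeds in a standard model of size $\theta$. For $\theta=\kappa$, use joint embedding and the proof of 1.2. For larger $\theta$, embed a continuous chain of smaller submodels step by step, using amalgamation, the induction hypothesis and 6.3.

So in $(U)_\theta$ we may allow arbitrary extensions. The remaining statements follow from 6.3. $\square_{7.2}$

Thus $(\mathfrak K,E)$ is $\mu$-good for every $\mu\ge\kappa$, and Part I applies in every cardinal. We compute ranks in size $\kappa$. The proofs of 4.2(2), 4.2(3), 4.3 and 5.2(4) compare two cardinals only through 4.2(1). By 7.2, they now hold for finite tuples between $\kappa$ and any larger cardinal.

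Call $M$ *locally standard* if each subset of size $\kappa$ lies in a standard submodel of size $\kappa$. Every $\kappa^+$-saturated model is locally standard.

**7.3 Claim.** Suppose $M$ is locally standard, has size $>\kappa$, and is not saturated. Then there is $\nu\in[\kappa,\|M\|)$ such that:

1. each subset of $M$ of size $\nu$ lies in a standard submodel of size $\nu$;
2. $M$ omits a type over one of these submodels.

*Proof.* Let $\nu\ge\kappa$ be least such that $M$ is not $\nu^+$-saturated. If $\nu=\kappa$, (1) is the hypothesis. Otherwise $M$ is $\nu$-model-homogeneous. Then any subset of size $\nu$ is covered by a fast chain of standard submodels of size $<\nu$, which gives (1). For (2), extend an omitted type to a standard submodel. $\square_{7.3}$

The next argument is that of [Va1, §9] for tame classes.

**7.4 Claim.** $\mathfrak K$ is categorical in $\beth_\delta$ whenever $\delta>0$ is divisible by $(2^\kappa)^+$.

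*Proof.* First we show:

$(*)$ There is $\chi_0<h(\kappa)$ such that all models of size $\ge\chi_0$ are $\kappa^+$-saturated.

Up to isomorphism, there are at most $2^\kappa$ pairs $(P,p)$ with $\|P\|=\kappa$ and $p$ a type over $P$. For each pair, the extensions of $P$ omitting $p$ form an AEC, after naming the elements of $P$. By 0.2(4), this class does not have arbitrarily large models. Now use 0.2(2) and $\mathrm{cf}(h(\kappa))>2^\kappa$.

Suppose $M$ has size $\beth_\delta$ and is not saturated. By $(*)$ and 7.3, it omits a type over a smaller standard $M_0$. We have $\beth_{(2^\kappa)^+}(\|M_0\|)\le\beth_\delta$. By 7.2, the hypothesis of 0.2(5) holds, and its conclusion contradicts $(*)$. $\square_{7.4}$

**7.5 Claim.** If $\mathfrak K$ is categorical in some $\theta^+$ with $\theta>\kappa$, then every locally standard model of size $>\kappa$ is saturated.

*Proof.* Let $M$ be a counterexample, and take $\nu$ from 7.3. Choose a standard $M_0\le M$ of size $\nu$ and a type $q$ over $M_0$ omitted in $M$, with $q$ of least possible rank. Choose $a\in M\setminus M_0$ and put $p=\mathrm{tp}(a/M_0)$. Both types have positive rank.

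$(*)_1$ All pairs realizing $(p,q)$ have the same type over $M_0$.

Take a standard $M_1\le M$ of size $\nu$ containing $M_0a$. If $b$ realizes $q$, then $\mathrm{tp}(b/M_1)$ is omitted in $M$. By minimality of the rank, $b\downarrow_{M_0}M_1$. Apply uniqueness.

Choose $P<_*M_0$ of size $\kappa$ over which neither $p$ nor $q$ forks. For standard $Q\ge P$, let $p_Q$ and $q_Q$ be the nonforking extensions of their restrictions to $P$.

$(*)_2$ If $\|Q\|=\theta$, then all realizations of $p_Q$ and $q_Q$ are independent over $Q$.

Otherwise there are two joint types over $Q$. By 7.2, they differ over a standard $P'$ of size $\kappa$ with $P\le P'\le Q$. Move $P'$ into $M_0$ over $P$, and take nonforking extensions of the two joint types to $M_0$. This contradicts $(*)_1$.

Now build an increasing continuous chain $\langle Q_i:i<\theta^+\rangle$ of standard models of size $\theta$ containing $P$. By 5.2(4), we can make each $(Q_i,Q_{i+1},a_i)$ dominated, with $a_i$ realizing $p_{Q_i}$. The chain is strictly increasing by 4.3(3).

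We must check that the union at a limit stage is standard. For $\kappa\le\rho<\theta$, each of its subsets of size $\rho$ lies in the union of a chain of at most $\rho^+$ standard submodels of size $\rho^+$. By 4.4, the union at the limit stage is $\rho^+$-saturated. So it is saturated, and hence standard.

Let $b$ realize $q_{Q_0}$. By induction, $b$ realizes $q_{Q_i}$ for every $i$. At successors use $(*)_2$ and domination, and at limits use 4.3(4). Hence $b\notin Q_i$ for all $i$. So $\bigcup Q_i$ has size $\theta^+$ and omits $q_{Q_0}$, contradicting 0.2(4). $\square_{7.5}$

**7.6 Theorem** (Theorem 0.1). Let $\mathfrak K$ have amalgamation and arbitrarily large models. Suppose $\mathrm{Cat}(\mathfrak K)$ is not contained in $[\kappa,\kappa^{+n}]$ for any $n<\omega$. Then $\mathrm{Cat}(\mathfrak K)=[\chi,\infty)$ for some $\chi<h(\kappa)$, and $\mathfrak K$ is $\chi$-tame.

*Proof.* By amalgamation, having a common extension is an equivalence relation on $\mathfrak K$. It has at most $2^\kappa$ classes, and each is an AEC with amalgamation and joint embedding. One of them, $\mathfrak K^*$, has arbitrarily large models. By categoricity and 0.2(2), the sizes of the models outside $\mathfrak K^*$ have a bound below $h(\kappa)$. Context 7.1 applies to $\mathfrak K^*$.

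The class $\mathfrak K^*$ is categorical in a successor above $\kappa^+$. This is part of the hypothesis unless the given categoricity cardinal is a limit. In that case it follows from 7.4 and 0.2(6).

By 7.5 and $(*)$ of 7.4, $\mathfrak K$ is categorical in some cardinal below $h(\kappa)$. Let $\chi=\min\mathrm{Cat}(\mathfrak K)$. The unique model of size $\chi$ is standard. So every larger model lies in $\mathfrak K^*$ and is locally standard. By 7.5 it is saturated. Hence $\mathrm{Cat}(\mathfrak K)=[\chi,\infty)$.

Every model of size $\ge\chi$ is now standard, so 7.2 gives $\chi$-tameness. $\square_{7.6}$

## References

[Ba] J. Baldwin, *Categoricity*, University Lecture Series 50, AMS, 2009.

[BaKo] J. Baldwin and A. Kolesnikov, Categoricity, amalgamation, and tameness, *Israel J. Math.* 170 (2009).

[BHHKK] M. Bays, B. Hart, T. Hyttinen, M. Kesälä and J. Kirby, Quasiminimal structures and excellence, *Bull. London Math. Soc.* 46 (2014).

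[GrVD] R. Grossberg and M. VanDieren, Categoricity from one successor cardinal in tame abstract elementary classes, *J. Math. Log.* 6 (2006).

[HaSh:323] B. Hart and S. Shelah, Categoricity over $P$ for first order $T$ or categoricity for $\varphi\in L_{\omega_1\omega}$ can stop at $\aleph_k$ while holding for $\aleph_0,\dots,\aleph_{k-1}$, *Israel J. Math.* 70 (1990).

[MaSh:285] M. Makkai and S. Shelah, Categoricity of theories in $L_{\kappa\omega}$, with $\kappa$ a compact cardinal, *Ann. Pure Appl. Logic* 47 (1990).

[OA1] OpenAI, Eventual categoricity for abstract elementary classes, preprint, September 2026, github.com/openai/math.

[OA2] OpenAI, A CH obstruction to a prescribed categoricity threshold, preprint, September 2026, github.com/openai/math.

[Sh:87b] S. Shelah, Classification theory for nonelementary classes I, Part B, *Israel J. Math.* 46 (1983).

[Sh:394] S. Shelah, Categoricity for abstract classes with amalgamation, *Ann. Pure Appl. Logic* 98 (1999); arXiv:math/9809197.

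[Sh:h] S. Shelah, *Classification Theory for Abstract Elementary Classes*, College Publications, 2009.

[ShVa] S. Shelah and S. Vasey, Categoricity and multidimensional diagrams, *J. Eur. Math. Soc.* 26 (2024).

[Va1] S. Vasey, Downward categoricity from a successor inside a good frame, *Ann. Pure Appl. Logic* 168 (2017).

[Va2] S. Vasey, Saturation and solvability in abstract elementary classes with amalgamation, *Arch. Math. Logic* 56 (2017).

[Va3] S. Vasey, The categoricity spectrum of large abstract elementary classes, *Selecta Math.* 25 (2019).

[VD] M. VanDieren, Symmetry and the union of saturated models in superstable abstract elementary classes, *Ann. Pure Appl. Logic* 167 (2016).
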